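\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{fact}{Fact}
\newtheorem*{problem}{Problem}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\otp}{\operatorname{otp}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}

\title[A separable Dowker space]{A solution to the separable Dowker space problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
I will prove in $\ZFC$ that there is a separable normal space whose
product with the unit interval is not normal.
This answers a question of M.~E.~Rudin from the 1970's; the earlier
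examples all required additional hypotheses.
The space has cardinality and weight at most $\aleph_2$, its points are
$G_\delta$ sets, and its closed discrete subsets are countable.
The main step is the construction of a Dowker space from $\aleph_2$
copies of a version of Moore's L space.
The copies are attached to one another by summing Moore's oscillation
coloring along the lower traces of walks on $\omega_2$.
\end{abstract}

\maketitle

\section{Introduction}

Many of the basic properties of topological
spaces\footnote{Throughout, ``space'' means Hausdorff space.}
survive multiplication by a compact metric space.
This is true of regularity, compactness, paracompactness, and the
Lindel\"of property.
For normality, the exact requirement was found by Dowker.

\begin{thm}\cite{Dowker}\label{Dowker_thm}
The following are equivalent for a normal space $X$:
\begin{enumerate}
\item $X\times[0,1]$ is normal.
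\item $X$ is countably paracompact.
\item If $D_m$ $(m<\omega)$ is a decreasing sequence of closed sets with
empty intersection, then there are open sets $U_m\supseteq D_m$ with
empty intersection.
\end{enumerate}
\end{thm}

A normal space which fails these conditions is a \emph{Dowker space}.
It took twenty years to find one without going beyond the usual axioms
of set theory ($\ZFC$), and another twenty-five to find a second.

\begin{thm}\cite{Rudin}
There is a Dowker space of cardinality $\aleph_\omega^{\aleph_0}$.
\end{thm}

\begin{thm}\cite{Balogh} \cite{KS}
There are Dowker spaces of cardinality $2^{\aleph_0}$ and of cardinality
$\aleph_{\omega+1}$.
\end{thm}

After finding her example, Rudin asked whether a Dowker space can be
small, and proposed several meanings for the word (see the introduction
of \cite{Weiss}).
This paper is about one of them.

\begin{problem}
(Rudin)
Is there, in $\ZFC$, a separable Dowker space?
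\end{problem}

Rudin herself obtained such a space from a Suslin line
\cite{Rudin_separable}.
Juh\'asz, Kunen, and Rudin obtained one from the Continuum Hypothesis.

\begin{thm}\cite{JKR}\label{JKR_thm} ($\CH$)
There is a first countable, hereditarily separable Dowker space of
cardinality $\aleph_1$.
\end{thm}

Weiss \cite{Weiss} gave a separable example using Martin's Axiom and a
diamond principle at the continuum.
Other hypotheses which yield small Dowker spaces are discussed in
\cite{RST}.

Two classical results limit the form which a $\ZFC$ solution can take.
First, the space cannot always be hereditarily separable.
Todor\v{c}evi\'c showed that the Proper Forcing Axiom makes every regular
hereditarily separable space Lindel\"of \cite{forcing_partition}, and a
regular Lindel\"of space is paracompact.
Second, if $2^{\aleph_0}<2^{\aleph_1}$, then a separable normal space has
no uncountable closed discrete subset \cite{Jones}.
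Hence one cannot in general start with an arbitrary Dowker space and
enlarge it by a countable dense set.

The closest earlier work is a recent theorem of Carvalho and Rodrigues.
Recall that a \emph{P-space} is one in which all $G_\delta$ sets are open.

\begin{thm}\cite{CR}\label{CR_thm}
There is a locally Lindel\"of Dowker P-space of cardinality $\aleph_2$.
\end{thm}

None of the $\ZFC$ examples above is separable.
Balogh's space has continuum many isolated points, and the others are
P-spaces, in which every countable set is closed.
I will show that Rudin's problem has a positive answer.

\begin{thm}\label{main}
There is a separable Dowker space.
It can be chosen so that its cardinality and weight are at most
$\min(\aleph_2,2^{\aleph_0})$, each of its points is a $G_\delta$, and
each of its closed discrete subsets is countable.
\end{thm}

Such a space is collectionwise normal, since normality suffices to
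separate a countable discrete family of closed sets.
In view of Theorem \ref{JKR_thm}, the case to be dealt with is the one in
which $\CH$ fails.
It will be derived from the next theorem, which needs no assumption about
the continuum.

\begin{thm}\label{X_thm}
There is a zero-dimensional Dowker space $X$ of cardinality $\aleph_2$
and weight at most $\aleph_2$ which is the increasing union of clopen
sets $X_\gamma$ $(\gamma<\omega_2)$ such that:
\begin{enumerate}
\item Each $X_\gamma$ is Lindel\"of.
\item Of any two disjoint closed subsets of $X$, one is contained in some
$X_\gamma$.
\item Each point of $X$ is a $G_\delta$.
\end{enumerate}
\end{thm}

The method comes from Moore's solution to the L space problem
\cite{Moore}.
Moore attached a finite set, the \emph{lower trace}, to each minimal walk
on $\omega_1$.
By counting oscillations on this set he obtained a coloring which takes
every value on every uncountable rectangle, and which defines a
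non-separable hereditarily Lindel\"of space.
I will put a copy of such a space above each ordinal less than
$\omega_2$, and use a lower trace on $\omega_2$ to map the lower copies
into the higher ones.
The hereditary Lindel\"of property then gives (1) and (3), and together
with the behavior of the coloring on rectangles it gives (2).

Several other ideas are borrowed as well.
Minimal walks are due to Todor\v{c}evi\'c \cite{walks}.
Applying a coloring of $\omega_1$ to countable ordinals read along a walk
on $\omega_2$ is a technique of Shelah \cite{Shelah}.
Obtaining a Dowker space by forcing any two unbounded closed sets to meet
is the plan followed by de Caux \cite{deCaux} and by many authors after
him.
It was Theorem \ref{CR_thm} which suggested looking for a locally
Lindel\"of example at $\omega_2$.
The final step, adjoining a countable dense set of isolated points, is
standard (compare \cite{vDP}).

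Section \ref{trace_section} defines the lower trace on $\omega_2$, and
Section \ref{L_section} collects what is needed from \cite{Moore}.
The space $X$ is defined in Section \ref{transport_section}, which also
contains the main lemmas.
Theorem \ref{X_thm} is proved in Section \ref{Dowker_section}.
Section \ref{separable_section} deduces Theorem \ref{main} and ends with
a short analysis of the example.

The reader needs only basic set theory and general topology.
A finite set $a$ of ordinals is listed in increasing order as
$a(0),a(1),\ldots$.
For sets of ordinals, $a<b$ means that each element of $a$ is below each
element of $b$, and $a<\beta$ means $a<\{\beta\}$.
A point $x$ is a \emph{condensation point} of a set $E$ if each
neighborhood of $x$ contains uncountably many elements of $E$.

\section{The lower trace on $\omega_2$}
\label{trace_section}

Put $C_{\xi+1}=\{\xi\}$ for $\xi<\omega_2$.
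For each limit ordinal $0<\xi<\omega_2$, fix a closed unbounded
$C_\xi\subseteq\xi$ of order type $\cf(\xi)$.
Notice that $C_\xi\cap\alpha$ is countable whenever $\alpha<\xi$.

\begin{defn}\cite{walks} (walk)
For $\alpha\leq\xi<\omega_2$, the walk from $\xi$ to $\alpha$ is the
sequence $\xi=\xi_0>\xi_1>\cdots>\xi_k=\alpha$ given by
$$\xi_{i+1}=\min(C_{\xi_i}\setminus\alpha).$$
\end{defn}

Moore's lower trace records the running maxima of the finite sets
$C_{\xi_i}\cap\alpha$.
On $\omega_2$ these sets may be infinite, and I will record the running
maxima of their order types.

\begin{defn} (lower trace)
With the notation above, put
$$L(\alpha,\xi)=
\Big\{\max_{j\leq i}\otp(C_{\xi_j}\cap\alpha):i<k\Big\}.$$
\end{defn}

Thus $L(\alpha,\xi)$ is a finite subset of $\omega_1$, which is empty
exactly when $\alpha=\xi$.
The two properties of the lower trace isolated in \cite{Moore} have the
following counterparts.

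\begin{fact}\label{L_lim}
If $\delta<\omega_2$ has cofinality $\omega_1$ and $\theta<\omega_1$,
then $\min L(\alpha,\delta)>\theta$ for all sufficiently large
$\alpha<\delta$.
\end{fact}

\begin{proof}
We have $\min L(\alpha,\delta)=\otp(C_\delta\cap\alpha)$, and $C_\delta$
has order type $\omega_1$.
\end{proof}

\begin{fact}\label{L_split}
If $\delta\leq\xi<\omega_2$ and $\cf(\delta)=\omega_1$, then for all
sufficiently large $\alpha<\delta$,
$$L(\delta,\xi)<L(\alpha,\delta)\qquad\text{and}\qquad
L(\alpha,\xi)=L(\delta,\xi)\cup L(\alpha,\delta).$$
\end{fact}

\begin{proof}
Let $\xi_0>\cdots>\xi_k$ be the walk from $\xi$ to $\delta$.
For $i<k$ the set $C_{\xi_i}\cap\delta$ is countable and hence bounded in
$\delta$.
Suppose that $\alpha<\delta$ is above all of these sets.
Then $C_{\xi_i}\cap\alpha=C_{\xi_i}\cap\delta$ for $i<k$.
The walk from $\xi$ to $\alpha$ therefore consists of the walk from $\xi$
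to $\delta$ followed by the walk from $\delta$ to $\alpha$, and its first
$k$ steps contribute exactly $L(\delta,\xi)$.
By Fact \ref{L_lim}, $L(\delta,\xi)<L(\alpha,\delta)$ if $\alpha$ is
large enough.
In this case the first $k$ steps have no effect on the later running
maxima, and the remaining steps contribute exactly $L(\alpha,\delta)$.
\end{proof}

\section{Basic facts about Moore's coloring}
\label{L_section}

The outcome of Moore's analysis of oscillations will be used in the
following form.\footnote{Take $d$ to be the function $o^*$ of the
preprint version of \cite{Moore}.
Item (1) is the case $l=1$ of Theorem 5.3 there.
Item (2) follows from the proposition in Section 7 there that the tree
$T(o)$ is Aronszajn.
Item (2) is needed only for Proposition \ref{countable_range}.}

\begin{thm}\cite{Moore}\label{Moore_thm}
There is a function $d:[\omega_1]^2\to\omega$ such that:
\begin{enumerate}
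\item If $0<k<\omega$, $\Acal\subseteq[\omega_1]^k$ is uncountable and
pairwise disjoint, $B\subseteq\omega_1$ is uncountable, and
$\chi:k\to2$, then some $a\in\Acal$ and $\beta\in B$ satisfy $a<\beta$
and $d(a(i),\beta)=\chi(i)$ for all $i<k$.
\item For each $\theta<\omega_1$, the set
$\{d(\cdot,\beta)\restriction\theta:\theta\leq\beta<\omega_1\}$ is
countable.
\end{enumerate}
\end{thm}

\begin{defn}
For $\zeta<\beta<\omega_1$, let $c(\zeta,\beta)$ be the least $j<\omega$
such that $d(\omega\cdot\zeta+j,\omega\cdot\beta)=1$, or $0$ if there is
no such $j$.
\end{defn}

\begin{fact}\label{c_fact}
The function $c$ satisfies item (1) of Theorem \ref{Moore_thm} for every
$\chi:k\to\omega$.
\end{fact}

\begin{proof}
Replace each $a$ in $\Acal$ by
$$\{\omega\cdot a(i)+j:i<k,\ j\leq\chi(i)\}$$
and each $\beta$ in $B$ by $\omega\cdot\beta$.
Apply Theorem \ref{Moore_thm}, asking for the value $1$ at the positions
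with $j=\chi(i)$ and the value $0$ at the others.
\end{proof}

\begin{defn}
For $\beta<\omega_1$, define $w_\beta:\omega_1\to\omega$ by
$$w_\beta(\zeta)=
\begin{cases}
c(\zeta,\beta)&\text{if }\zeta<\beta,\\
1&\text{if }\zeta=\beta,\\
0&\text{if }\zeta>\beta.
\end{cases}$$
Let
$$F=\{w_\beta+n:\beta<\omega_1,\ n<\omega\},$$
where $n$ is added to every coordinate.
Give $F$ the topology inherited from the product $\omega^{\omega_1}$ of
discrete spaces.
\end{defn}

An element $f=w_\beta+n$ of $F$ determines both $\beta$ and $n$, which
will be denoted $\beta(f)$ and $n(f)$.
Observe that $n(f)$ is the least value of $f$.
The space $F$ is zero-dimensional, has cardinality $\aleph_1$, and has
weight at most $\aleph_1$.

The next lemma says that $F$ is hereditarily Lindel\"of.
This is essentially Moore's theorem; a proof is included because $F$
differs slightly from the space in \cite{Moore}.

\begin{lem}\label{condensation}
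If $E\subseteq F$ is uncountable, then all but countably many elements of
$E$ are condensation points of $E$.
\end{lem}

\begin{proof}
Otherwise there are an uncountable $E_0\subseteq E$ and, for each $f$ in
$E_0$, a finite function $p_f\subseteq f$ which has only countably many
extensions in $E$.
We may suppose that $\beta(f)\in\dom(p_f)$.
By the $\Delta$-system lemma we may shrink $E_0$ so that, for some $n$,
$r$, $k>0$, and $\chi:k\to\omega$, the following hold:
\begin{enumerate}
\item $n(f)=n$ for all $f$ in $E_0$.
\item $r\subseteq\dom(p_f)$, and the sets $a_f=\dom(p_f)\setminus r$ are
pairwise disjoint and have $k$ elements.
\item $f\restriction r$ does not depend on $f$.
\item $f(a_f(m))=n+\chi(m)$ for all $m<k$.
\end{enumerate}
Recursively choose $f_i$ $(i<\omega_1)$ in $E_0$ so that whenever $i<j$,
$$p_{f_i}\not\subseteq f_j\qquad\text{and}\qquad\beta(f_i)<\min a_{f_j}.$$
This is possible because only countably many elements of $E_0$ are ruled
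out at each stage.

Apply Fact \ref{c_fact} to $\{a_{f_i}:i\text{ is even}\}$ and
$\{\beta(f_j):j\text{ is odd}\}$.
We obtain $i\neq j$ such that $a_{f_i}<\beta(f_j)$ and
$$c\big(a_{f_i}(m),\beta(f_j)\big)=\chi(m)$$
for all $m<k$.
The inequality forces $i<j$.
The equations show that $f_j$ agrees with $f_i$ on $a_{f_i}$.
Since the two functions also agree on $r$, we have
$p_{f_i}\subseteq f_j$, a contradiction.
\end{proof}

\begin{fact}\label{F_Gdelta}
Each point of $F$ is a $G_\delta$.
\end{fact}

\begin{proof}
Suppose that $\{f\}$ is not a $G_\delta$.
For each $\theta<\omega_1$ there is then a $g_\theta\neq f$ in $F$ which
agrees with $f$ below $\theta$.
If $g_\theta(\zeta)\neq f(\zeta)$, then the neighborhood
$\{g:g(\zeta)=g_\theta(\zeta)\}$ of $g_\theta$ omits $g_{\theta'}$ for all
$\theta'>\zeta$.
Hence $\{g_\theta:\theta<\omega_1\}$ is uncountable and contains none of
its condensation points, contrary to Lemma \ref{condensation}.
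\end{proof}

The behavior of $c$ on rectangles enters through the following lemma.

\begin{lem}\label{values}
If $E\subseteq F$ is uncountable, then there is a $\theta<\omega_1$ such
that $\{f(\zeta):f\in E\}$ is cofinite in $\omega$ whenever
$\theta\leq\zeta<\omega_1$.
\end{lem}

\begin{proof}
Fix $n$ such that $B=\{\beta:w_\beta+n\in E\}$ is uncountable.
If the lemma fails, then there are an uncountable $A\subseteq\omega_1$
and an $m<\omega$ such that $f(\zeta)\neq n+m$ for all $\zeta\in A$ and
$f\in E$.
By Fact \ref{c_fact} with $k=1$, there are $\zeta\in A$ and $\beta\in B$
with $\zeta<\beta$ and $c(\zeta,\beta)=m$.
But then $w_\beta+n$ takes the value $n+m$ at $\zeta$.
\end{proof}

\section{Transporting the L space along the lower trace}
\label{transport_section}

Each finite subset of $\omega_1$ gives rise to a map from $F$ to itself.

\begin{defn}
For $\nu<\omega_1$, define $\psi_\nu:F\to F$ by
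$$\psi_\nu(f)=w_\nu+f(\nu).$$
For $s=\{\nu_0<\cdots<\nu_l\}\subseteq\omega_1$, put
$\phi_s=\psi_{\nu_0}\circ\cdots\circ\psi_{\nu_l}$.
Let $\phi_\emptyset$ be the identity.
\end{defn}

Unwinding the composition gives
$$\phi_s(f)=w_{\nu_0}+\sum_{i<l}c(\nu_i,\nu_{i+1})+f(\nu_l).$$
The following properties can be read off from the definition and this
formula.

\begin{fact}\label{phi_fact}
Let $s$ and $t$ be finite subsets of $\omega_1$ and let $f\in F$.
\begin{enumerate}
\item $\phi_s$ is continuous.
\item If $s<t$, then $\phi_{s\cup t}=\phi_s\circ\phi_t$.
\item $n(\phi_s(f))\geq n(f)$.
\item If $s\neq\emptyset$, then $\beta(\phi_s(f))=\min s$.
\item If $s\neq\emptyset$, then $\phi_s(f)$ is determined by $s$ and
$f(\max s)$.
\end{enumerate}
\end{fact}

We can now define the space.
Let $F^*$ be the result of adding an isolated point $*$ to $F$, so that
$F$ is clopen in $F^*$.

\begin{defn}
Let $X=\omega_2\times F$.
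For $\xi<\omega_2$, define $H_\xi:X\to F^*$ by
$$H_\xi(\alpha,f)=
\begin{cases}
\phi_{L(\alpha,\xi)}(f)&\text{if }\alpha\leq\xi,\\
*&\text{if }\xi<\alpha.
\end{cases}$$
Give $X$ the coarsest topology which makes every $H_\xi$ continuous.
\end{defn}

The ordinal $\alpha$ is the \emph{height} of $(\alpha,f)$.
A subset of $X$ is \emph{bounded} if the heights of its elements are
bounded in $\omega_2$.
Put
$$X_\gamma=(\gamma+1)\times F=H_\gamma^{-1}(F),$$
and note that this set is clopen.

If $x=(\alpha,f)$, then $\alpha$ is the least $\xi$ with $H_\xi(x)\neq *$,
and $f=H_\alpha(x)$.
The maps $H_\xi$ therefore embed $X$ into $(F^*)^{\omega_2}$.
In particular, $X$ is Hausdorff and has a base of at most $\aleph_2$
clopen sets.
By Fact \ref{phi_fact}(1), the map $f\mapsto(\alpha,f)$ from $F$ into $X$
is continuous for each $\alpha$.

The first lemma shows that a point whose height is just below an ordinal
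$\delta$ of cofinality $\omega_1$ resembles its image at height $\delta$.

\begin{lem}\label{coherence}
Suppose that $\delta<\omega_2$ has cofinality $\omega_1$ and that
$I\subseteq\omega_2$ is countable.
There is a $\gamma<\delta$ such that
$$H_\xi(x)=H_\xi\big(\delta,H_\delta(x)\big)$$
whenever $\xi\in I$ and the height of $x$ is strictly between $\gamma$
and $\delta$.
\end{lem}

\begin{proof}
Since $\cf(\delta)=\omega_1$, it is enough to treat a single $\xi$.
If $\xi<\delta$, take $\gamma=\xi$; both sides are then $*$.
If $\delta\leq\xi$, then Facts \ref{L_split} and \ref{phi_fact}(2) show
that for all sufficiently large $\alpha<\delta$ and all $f$,
$$H_\xi(\alpha,f)
=\phi_{L(\delta,\xi)}\big(\phi_{L(\alpha,\delta)}(f)\big)
=H_\xi\big(\delta,H_\delta(\alpha,f)\big).$$
\end{proof}

\begin{lem}\label{limits}
Let $x_i$ $(i<\omega_1)$ be points of $X$ whose heights are strictly
increasing and have supremum $\delta$.
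Put $E=\{H_\delta(x_i):i<\omega_1\}$.
\begin{enumerate}
\item $E$ has uncountably many condensation points in $F$.
\item If $h$ is a condensation point of $E$, then $(\delta,h)$ is a
condensation point of $\{x_i:i<\omega_1\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\alpha_i$ be the height of $x_i$, and note that
$\cf(\delta)=\omega_1$.
By Fact \ref{phi_fact}(4),
$$\beta\big(H_\delta(x_i)\big)=\min L(\alpha_i,\delta).$$
By Fact \ref{L_lim} these ordinals are unbounded in $\omega_1$.
Thus $E$ is uncountable, and (1) follows from Lemma \ref{condensation}.

For (2), let
$$U=\bigcap_{\xi\in I}H_\xi^{-1}(V_\xi)$$
be a basic neighborhood of $(\delta,h)$, where $I$ is finite and each
$V_\xi$ is open in $F^*$.
The set $\{g\in F:(\delta,g)\in U\}$ is a neighborhood of $h$.
Hence $(\delta,H_\delta(x_i))\in U$ for uncountably many $i$.
By Lemma \ref{coherence}, $x_i\in U$ for all but countably many of
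these $i$.
\end{proof}

We now come to the main lemma.
Lemma \ref{limits} is used twice in its proof: first to show that an
unbounded closed set has many uncountable sections, and then to produce a
common point of two such sets.

\begin{lem}\label{meet}
Any two unbounded closed subsets of $X$ intersect.
\end{lem}

\begin{proof}
Let $A$ and $B$ be closed and unbounded.
For $\delta<\omega_2$, put
$$A(\delta)=\{f:(\delta,f)\in A\},\qquad
B(\delta)=\{f:(\delta,f)\in B\}.$$
Let $S$ consist of those $\delta<\omega_2$ of cofinality $\omega_1$ such
that both $\{\alpha<\delta:A(\alpha)\neq\emptyset\}$ and
$\{\alpha<\delta:B(\alpha)\neq\emptyset\}$ are cofinal in $\delta$.
This set is stationary in $\omega_2$.

Let $\delta$ be in $S$.
Each of $A$ and $B$ contains an $\omega_1$-sequence whose heights
increase strictly to $\delta$.
Since $A$ and $B$ are closed, Lemma \ref{limits} implies that $A(\delta)$
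and $B(\delta)$ are uncountable.
Two cofinite subsets of $\omega$ intersect, so Lemma \ref{values} gives a
$\theta_\delta<\omega_1$ with the following property:
\begin{itemize}
\item[$(\dagger)$] If $\theta_\delta\leq\zeta<\omega_1$, then
$f(\zeta)=g(\zeta)$ for some $f\in A(\delta)$ and $g\in B(\delta)$.
\end{itemize}

Since $|S|=\aleph_2$, there are a $\theta<\omega_1$ and a strictly
increasing sequence $\delta_i$ $(i<\omega_1)$ in $S$ with
$\theta_{\delta_i}=\theta$ for all $i$.
Let $\eta$ be the supremum of this sequence.
By Fact \ref{L_lim}, after discarding an initial part of the sequence we
may assume that
$$\zeta_i=\max L(\delta_i,\eta)$$
is greater than $\theta$ for every $i$.
Use $(\dagger)$ to pick $f_i\in A(\delta_i)$ and $g_i\in B(\delta_i)$
with $f_i(\zeta_i)=g_i(\zeta_i)$.
By Fact \ref{phi_fact}(5),
$$H_\eta(\delta_i,f_i)=H_\eta(\delta_i,g_i).$$

The two sequences $(\delta_i,f_i)$ $(i<\omega_1)$ and $(\delta_i,g_i)$
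$(i<\omega_1)$ therefore give rise to the same set $E$ in
Lemma \ref{limits}.
Let $h$ be a condensation point of $E$.
Then $(\eta,h)$ is in the closure of both sequences and hence in
$A\cap B$.
\end{proof}

\section{A Dowker space with Lindel\"of initial segments}
\label{Dowker_section}

The cardinality, weight, and zero-dimensionality of $X$ are clear from
its definition, and item (2) of Theorem \ref{X_thm} is Lemma \ref{meet}.
The three propositions of this section supply the rest of that theorem.

\begin{prop}\label{Lindelof}
Each $X_\gamma$ is Lindel\"of.
\end{prop}

\begin{proof}
First we show that every uncountable $Z\subseteq X_\gamma$ has a
condensation point in $X_\gamma$.
If uncountably many elements of $Z$ have the same height $\alpha$, this
follows from Lemma \ref{condensation} and the continuity of
$f\mapsto(\alpha,f)$.
Otherwise $Z$ contains an $\omega_1$-sequence whose heights increase
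strictly to some $\delta\leq\gamma$, and Lemma \ref{limits} applies.

Now suppose that some open cover of $X_\gamma$ has no countable subcover.
Since $|X_\gamma|=\aleph_1$, it has a subcover of the form
$\{U_i:i<\omega_1\}$.
Choose $z_i\in X_\gamma\setminus\bigcup_{j\leq i}U_j$.
Each $U_j$ contains $z_i$ for only countably many $i$.
Hence $\{z_i:i<\omega_1\}$ is uncountable and has no condensation point
in $X_\gamma$, a contradiction.
\end{proof}

Every subset of $X$ of cardinality $\aleph_1$ is bounded.
It follows that $X$ has no uncountable closed discrete subset.

\begin{prop}\label{X_Dowker}
$X$ is a Dowker space.
\end{prop}

\begin{proof}
Let $A$ and $B$ be disjoint closed sets.
By Lemma \ref{meet} we may assume that $A\subseteq X_\gamma$ for some
$\gamma$.
The clopen set $X_\gamma$ is regular and Lindel\"of and therefore normal.
Choose disjoint open $U,V\subseteq X_\gamma$ containing $A$ and
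$B\cap X_\gamma$ respectively.
Then $U$ and $V\cup(X\setminus X_\gamma)$ separate $A$ from $B$.
Thus $X$ is normal.

For $m<\omega$, put
$$D_m=\{(\alpha,f)\in X:n(f)\geq m\}.$$
These sets are unbounded, form a decreasing sequence, and have empty
intersection.
To see that they are closed, observe that
$$G_m=\{f\in F:n(f)<m\}=\bigcup_{\zeta<\omega_1}\{f\in F:f(\zeta)<m\}$$
is open in $F^*$, and that
$$X\setminus D_m=\bigcup_{\xi<\omega_2}H_\xi^{-1}(G_m).$$
Here the left side is contained in the right because
$H_\alpha(\alpha,f)=f$, and the reverse inclusion is
Fact \ref{phi_fact}(3).

If $U_m\supseteq D_m$ is open, then $X\setminus U_m$ is bounded by
Lemma \ref{meet}.
A countable union of bounded sets is bounded, and so
$\bigcap_{m<\omega}U_m\neq\emptyset$.
By Theorem \ref{Dowker_thm}, $X$ is not countably paracompact.
\end{proof}

\begin{prop}\label{X_Gdelta}
Each point of $X$ is a $G_\delta$.
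\end{prop}

\begin{proof}
Let $x=(\alpha,f)$.
By Fact \ref{F_Gdelta}, the set $P=H_\alpha^{-1}(\{f\})$ is a $G_\delta$
containing $x$.
All of its other elements have height less than $\alpha$.
It suffices to cover these by countably many of the clopen sets
$X_\gamma$ with $\gamma<\alpha$.

This is trivial unless $\cf(\alpha)=\omega_1$.
In that case, if $(\alpha',f')\in P$ and $\alpha'<\alpha$, then
$\min L(\alpha',\alpha)=\beta(f)$ by Fact \ref{phi_fact}(4).
By Fact \ref{L_lim}, the ordinals $\alpha'$ with this property are
bounded below $\alpha$.
\end{proof}

\section{A separable Dowker space}
\label{separable_section}

It remains to adjoin a countable dense set without losing normality.
This is possible because a Lindel\"of space remains Lindel\"of when
countably many points are added to it.

\begin{proof}[Proof of Theorem \ref{main}]
If $\CH$ holds, then the space of Theorem \ref{JKR_thm} is as required.
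Being first countable and of cardinality $\aleph_1$, it has weight at
most $\aleph_1$ and its points are $G_\delta$ sets.
Being hereditarily separable, it has no uncountable discrete subspace.

Assume from now on that $\aleph_2\leq2^{\aleph_0}$.
Let $\Bcal$ be a base for $X$ which consists of $\aleph_2$ clopen sets
and includes every $X_\gamma$.
Using the characteristic functions of the members of $\Bcal$, identify
$X$ with a subspace of the compact group $K=2^{\Bcal}$.
By the Hewitt--Marczewski--Pondiczery theorem, a product of at most
$2^{\aleph_0}$ separable spaces is separable
\cite[Theorem 2.3.15]{Engelking}.
Hence $K$ has a countable dense subset $Q$.
Since $|X+Q|\leq\aleph_2<|K|$, we may translate $Q$ by an element outside
$X+Q$ and so assume that $Q\cap X=\emptyset$.

Let $Y=X\cup Q$, with the topology generated by the subspace topology
from $K$ together with the singletons of $Q$.
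This is a zero-dimensional Hausdorff space whose cardinality and weight
are at most $\aleph_2$.
Every neighborhood of a point of $X$ contains the trace on $Y$ of a
non-empty open subset of $K$, so $Q$ is dense and $Y$ is separable.

The set $X$ is a closed $G_\delta$ in $Y$ with countable complement, and
it inherits its original topology.
It follows from Section \ref{Dowker_section} that each point of $Y$ is a
$G_\delta$ and that each closed discrete subset of $Y$ is countable.
Since countable paracompactness passes to closed subspaces, $Y$ is not
countably paracompact.

Finally we verify that $Y$ is normal.
For $\gamma<\omega_2$, let $Y_\gamma$ be the set of points of $Y$ which
take the value $1$ at the coordinate $X_\gamma\in\Bcal$.
This set is clopen and $Y_\gamma\cap X=X_\gamma$.
It is the union of a Lindel\"of subspace and a countable set, so it is
Lindel\"of and hence normal.

Let $A$ and $B$ be disjoint closed subsets of $Y$.
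By Lemma \ref{meet} we may assume that $A\cap X\subseteq X_\gamma$ for
some $\gamma$.
The set $A'=A\setminus Y_\gamma$ is closed, and it is also open since it
is a subset of $Q$.
Choose disjoint open $U,V\subseteq Y_\gamma$ containing $A\cap Y_\gamma$
and $B\cap Y_\gamma$ respectively.
Then
$$U\cup A'\qquad\text{and}\qquad
V\cup\big(Y\setminus(Y_\gamma\cup A')\big)$$
are disjoint open sets containing $A$ and $B$ respectively.
\end{proof}

\begin{remark}
If one wants only a separable Dowker space, the argument above applies to
any zero-dimensional Dowker space of cardinality and weight $\aleph_2$
which satisfies (1) and (2) of Theorem \ref{X_thm}.
I do not claim that an L space is the only route to these two properties.
Item (3), however, separates $X$ from the spaces of \cite{CR}, \cite{KS},
and \cite{Rudin}, since a $G_\delta$ point of a P-space is isolated.
\end{remark}

Moore showed that continuous real valued functions on his L space have
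countable range.
This property passes to the spaces built here.

\begin{prop}\label{countable_range}
Every continuous real valued function on $X$, and hence on $Y$, has
countable range.
\end{prop}

\begin{proof}
For countable $I\subseteq\omega_2$ and $\theta<\omega_1$, put
$$\pi_{I,\theta}(x)=\langle H_\xi(x)\restriction\theta:\xi\in I\rangle,$$
where $*\restriction\theta=*$.
We first check that $\pi_{I,\theta}$ has countable range.
If not, it is injective on an uncountable set $Z$.
By shrinking $Z$, we may assume that the heights of its elements are
either all equal to some $\delta$ or else increase strictly to some
$\delta$ of cofinality $\omega_1$.
In the second case, Lemma \ref{coherence} allows us to discard countably
many elements and replace each remaining $x$ by $(\delta,H_\delta(x))$.
Hence we need only consider the first case.

Let $\theta'\geq\theta$ be a countable ordinal above $L(\delta,\xi)$ for
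all $\xi\geq\delta$ in $I$.
By Fact \ref{phi_fact}(5), $\pi_{I,\theta}(\delta,f)$ is determined by
$f\restriction\theta'$.
For $\beta\geq\theta'$, the function $w_\beta\restriction\theta'$ is
determined by $d(\cdot,\omega\cdot\beta)\restriction\omega\cdot\theta'$.
Theorem \ref{Moore_thm}(2) thus implies that
$\{f\restriction\theta':f\in F\}$ is countable, a contradiction.

Now let $g:X\to\mathbb{R}$ be continuous.
For rationals $p<q$, Lemma \ref{meet} shows that one of the sets
$\{x:g(x)\leq p\}$ and $\{x:g(x)\geq q\}$ is bounded.
Consequently $g$ is constant outside some $X_\gamma$.
For each rational $q$, the set $\{x\in X_\gamma:g(x)>q\}$ is an open
$F_\sigma$ in a Lindel\"of space, and is therefore a countable union of
basic open sets.
We may take each of these basic sets to depend on finitely many
coordinates of finitely many $H_\xi$.
Hence there are $I$ and $\theta$ such that $g\restriction X_\gamma$
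factors through $\pi_{I,\theta}$, and the range of $g$ is countable.
\end{proof}

The space $X$ is not countably tight.
In Lemma \ref{limits}, each countable subset of the sequence lies in a
clopen set $X_\gamma$ which omits $(\delta,h)$.
The construction therefore leaves the following open.

\begin{question}
Is there, in $\ZFC$, a separable Dowker space of countable tightness?
\end{question}

\end{document}
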